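\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{d_{TV}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Samp}{Samp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\poly}{poly}

\title{Samplers That Match Independent Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $t$ runs of a black-box algorithm that tosses $m$ coins and outputs
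$\ell$ bits. Standard methods of recycling randomness make the $t$ outputs
statistically close to independent using about $m+O(t\ell)$ random bits. We
show that this sum can be replaced by a maximum. For short outputs and
inverse-polynomial error, we give an explicit sampler using
$\max(m,t\ell)+O(\log^3(mt))$ random bits, and $\max(m,t\ell)-1$ bits are
necessary. When $t\le m^{0.99}$ we use only $m+O(\log m)$ bits, so that a
logarithmic number of extra coins buys polynomially many independent runs.

Since the entire joint distribution is correct, tail bounds for independent
samples carry over. This gives optimal sample complexity for subgaussian and
subexponential functions, whose samplers were studied by B\l{}asiok (SODA'18)
and Agrawal (RANDOM'19), as long as that complexity is at most $m^{0.99}$. The
same method gives averaging samplers for bounded functions with
$O(\log(1/\delta)/\eps^2)$ samples and $m+O(\log(1/\delta\eps))$ random bits
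whenever $\eps\ge 1/\poly(m)$ and $\log(2/\delta)\le m^{1/4}$, and a sampler
that matches independent sampling in every normed space of moderate dimension.
All of our constructions move away from a random point along steps that are
extracted from that same point.
\end{abstract}

\section{Introduction}
\subsection{Averaging samplers}

A sampler turns a short random string into many points of $\zo^m$ that can be
used in place of independent ones. In the most studied version, the points are
used to estimate a mean.

\begin{defn}[Bellare and Rompel \cite{BR94}]\label{def:averaging}
Let $\mathcal F$ be a class of functions $\zo^m\to\R$. A map
$\Samp:\zo^n\to(\zo^m)^t$ is a \emph{$(\delta,\eps)$ averaging sampler} for
$\mathcal F$ if every $f\in\mathcal F$ satisfies
\[
  \Pr_{x\sim U_n}\left[\Bigl|\frac1t\sum_{i=1}^t f(\Samp(x)_i)-\E f(U_m)\Bigr|
  >\eps\right]\le\delta .
\]
We call $n$ the \emph{randomness complexity}, $n-m$ the \emph{overhead}, and $t$
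the \emph{sample complexity}. By default $\mathcal F$ consists of the
$[0,1]$-valued functions.
\end{defn}

Independent sampling needs $t=O(\log(1/\delta)/\eps^2)$, which is optimal
\cite{CEG95}, and the aim is to match this with little overhead. Progress has
been made one class of functions at a time. For bounded functions and
$\delta\le\eps$, Xun and Zuckerman \cite{XZ25} obtain overhead
$O(\log(1/\delta))$ with $O((\log(1/\delta)/\eps^2)^{1+\alpha})$ samples for any
constant $\alpha>0$. Cheng and Wu \cite{CW26} extend this to matrix-valued
functions, and also reach the optimal sample complexity with an overhead that is
larger by a logarithmic factor. For the subgaussian functions considered by
B\l{}asiok \cite{Bla18}, Agrawal \cite{Agr19} obtains overhead
$O(\log(1/\delta))$ with $\poly(\log(1/\delta),1/\eps)$ samples.

We ask for a guarantee that does not refer to a class of functions or to a
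statistic: the observed values should simply have the right joint distribution.

\begin{defn}\label{def:faithful}
A map $\Samp:\zo^n\to(\zo^m)^t$ is an \emph{$(\ell,\delta)$ faithful sampler} if
for all functions $f_1,\dots,f_t:\zo^m\to\zo^\ell$, the distribution of
\[
  \bigl(f_1(\Samp(x)_1),\dots,f_t(\Samp(x)_t)\bigr),\qquad x\sim U_n,
\]
is within total variation distance $\delta$ of the product distribution
$f_1(U_m)\times\dots\times f_t(U_m)$.
\end{defn}

One should think of $f_i$ as a randomized algorithm with $m$ coins and $\ell$
output bits. No bound is placed on its complexity, or on the complexity of
whatever is done with the outputs.

Faithful samplers can be built by recycling randomness
\cite{IZ89,NZ96,INW94}. A run reveals only $\ell$ bits about its coins, so the
other $m-\ell$ bits can be extracted and used again. This leads to randomness
complexity $m+O(t\ell+\log t\cdot\log(t/\delta))$; see Hoza and Klivans
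\cite{HK18}. To our knowledge, all previous constructions pay $\Omega(\ell)$
fresh bits for each additional run. That cost is unavoidable if each $f_i$ may
be chosen after seeing the earlier outputs
(Proposition~\ref{prop:adaptive}).

Our main result is that the cost disappears when the functions are fixed in
advance. The $m$ bits that pay for the first run can also pay for the entropy of
all the outputs. Throughout the paper we write
\[
  \Lambda=\log(2mt/\delta).
\]

\begin{thm}[Informal version of Theorem~\ref{thm:max}]\label{intro:max}
For all $m$, $t$, $\ell\le m$ and $\delta$, there is an explicit $(\ell,\delta)$
faithful sampler with randomness complexity
\[
  \max(m,t\ell)+O\bigl((\ell+\Lambda)\,\Lambda\log(2t)\bigr).
\]
\end{thm}

Every faithful sampler with $\delta\le1/2$ needs $\max(m,t\ell)-1$ bits
(Proposition~\ref{prop:lb}), and the second term above is of lower order
whenever $t\ge\Lambda^4$. For example, $m$ runs of a decision procedure with $m$
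coins can be simulated to within inverse-polynomial error using $m+O(\log^3m)$
coins in total. With somewhat fewer runs, the overhead becomes logarithmic.

\begin{thm}[Informal version of Theorem~\ref{thm:short}]\label{intro:short}
For $t\le m^{0.99}$, $\ell=O(\log m)$ and $\delta\ge2^{-m/4}$, there is an
explicit $(\ell,\delta)$ faithful sampler with overhead
$O(\Lambda\log(2+\Lambda/\log m))$. In particular, the overhead is $O(\log m)$
when $\delta=1/\poly(m)$.
\end{thm}

The last bound is optimal up to a constant factor, already for two runs with
one-bit outputs. Table~\ref{table:faithful} summarizes the situation.

\begin{table}[ht]
\centering
\caption{Randomness complexity of $(\ell,\delta)$ faithful samplers with $t$
samples from $\zo^m$}
\label{table:faithful}
\smallskip
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|}\hline
Method & Randomness complexity & Regime\\\hline
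Independent samples & $tm$ & All\\\hline
Recycling \cite{INW94,HK18} & $m+O(t\ell+\log t\cdot\log(t/\delta))$ & All\\\hline
Theorem~\ref{thm:max} & $\max(m,t\ell)+O((\ell+\Lambda)\Lambda\log(2t))$ & All\\\hline
Theorem~\ref{thm:short} & $m+O(\log m)$ &
  $t\le m^{0.99}$, $\ 2^\ell/\delta\le\poly(m)$\\\hline
Lower bound & $\max(m,t\ell)-1$ & $\delta\le1/2$\\\hline
Lower bound & $m+\log(1/\delta)-3$ & $t\ge2$, $\ 2^{-m}\le\delta\le1/2$\\\hline
Lower bound, adaptive $f_i$ & $m+(t-1)\ell-1$ & $\delta\le1/2$\\\hline
\end{tabular}
\end{table}

A faithful sampler inherits the concentration inequalities that hold for
independent samples. If only an average is needed, the same method also keeps
the overhead logarithmic in $1/\delta$ when $\delta$ is very small.

\begin{thm}[Informal version of Corollary~\ref{cor:subexp} and
Theorems~\ref{thm:normed} and~\ref{thm:bounded}]\label{intro:samplers}
There are explicit averaging samplers with the following parameters.
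\begin{itemize}
\item For subgaussian and subexponential functions:
  $t=O(\log(2/\delta)/\eps^2)$ samples and overhead
  $O(\Lambda\log(2+\Lambda/\log m))$, provided $t\le m^{0.99}$.
\item For functions into the unit ball of any $d$-dimensional normed space: as
  many samples as independent sampling needs and overhead $O(\log(m/\delta))$,
  provided $td\le m^{0.99}$, $\eps\ge1/\poly(m)$ and $\delta\ge2^{-m/4}$. The
  sampler does not depend on the norm.
\item For $[0,1]$-valued functions: $O(\log(2/\delta)/\eps^2)$ samples and
  overhead $O(\log(2/\delta\eps))$, provided $\eps\ge1/\poly(m)$ and
  $\log(2/\delta)\le m^{1/4}$.
\end{itemize}
\end{thm}

The third item has optimal sample complexity together with the overhead of
\cite{XZ25}, and it covers all inverse-polynomial $\eps$ and $\delta$. Its
restrictions are real. Bellare and Rompel's problem asks for optimal samplers
for all parameters, and we do not solve it when $m$ is small compared with
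$1/\eps$ or $\log(1/\delta)$.

\subsection{Randomness extractors}

Our only essential tool is the following object.

\begin{defn}[Nisan and Zuckerman \cite{NZ96}]\label{def:extractor}
A map $\Ext:\zo^n\times\zo^d\to\zo^r$ is a \emph{$(k,\eps)$ extractor} if
$\Ext(X,U_d)$ is within total variation distance $\eps$ of $U_r$ for every $X$
that takes no value with probability greater than $2^{-k}$.
\end{defn}

In the usual recycling argument, an extractor makes each sample nearly uniform
given the earlier outputs. This is why a sum appears: the seed must still have
$m$ bits of entropy after $(t-1)\ell$ bits have been revealed. Our samples do
not have this property, and we argue directly about the outputs.

Start from a uniform point $x\in\F_2^m$ and take the samples
$z_i=x+B(\sigma_i)$, where $B$ is a small-bias generator and the $\sigma_i$ are
short labels. Independent labels would make the outputs nearly independent, but
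they cost more than $t$ bits. We extract the labels from $x$ itself. This looks
circular, since $f_i(z_i)$ depends on $x$. But suppose that only one bit of each
label is left to be chosen. Then each run has two possible outputs, and the
table of all these possibilities is a function of $x$ that is only $2t\ell$ bits
long. If this is well below $m$, then $x$ has high entropy given the table, and
an extractor with a logarithmic seed makes all $t$ choices nearly uniform and
independent of the table.

The argument does not use up the entropy of $x$. We can repeat it for the next
bit of the labels with the same $x$ and a new extractor seed, because that step
conditions on a different table. In the end the labels may be far longer than
the whole seed, and far from uniform, and yet the outputs have the right
distribution. Choosing several bits of each label at once reduces the number of
rounds to a constant, and processing the runs in shrinking batches brings
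$t\ell$ all the way up to the length of the seed.

Several ingredients are due to others. Extracting an algorithm's coins from its
own input goes back to Goldreich and Wigderson \cite{GW02}, and Zimand
\cite{Zim08} and Shaltiel \cite{Sha11} apply it to computations that learn
little about their input. Conditioning on a short record before extracting is
the method of Nisan and Zuckerman \cite{NZ96} and of Raz and Reingold
\cite{RR99}. For very small $\delta$ we add the gradual alphabet reduction of
Gopalan, Meka, Reingold, Trevisan and Vadhan \cite{GMRTV12} and of Gopalan, Kane
and Meka \cite{GKM18}. Section~\ref{sec:bounded} also uses composition of
samplers and moment bounds, as in \cite{BR94,XZ25}. Our contribution is the
round-by-round extraction of labels from the point being perturbed
(Lemma~\ref{lem:select}), and the samplers that result from it.

\subsection{Future directions}

The additive term in Theorem~\ref{intro:max} is linear in $\ell$. We do not know
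how to remove this dependence even for $t=2$. Doing so would give an explicit
graph of quasi-polylogarithmic degree in which the colors at the two ends of a
random edge are nearly independent, for every coloring with polynomially many
colors.

It would also be good to remove the factor $\log(2+\Lambda/\log m)$ from
Theorem~\ref{intro:short}. This would give B\l{}asiok's parameters \cite{Bla18}
for subgaussian functions whenever $\log m\le\log(1/\delta)\le m^{0.9}$, by an
argument that applies equally to any other tail condition.

Finally, a faithful sampler cannot have more samples than random bits, up to an
additive constant. So optimal averaging samplers for short strings, say with $m$
and $\log(1/\delta)$ both of order $\log(1/\eps)$, will need a different idea.

\section{Preliminaries}
\subsection{Distances and explicitness}

Logarithms are in base $2$, and $U_n$ is the uniform distribution on $\zo^n$,
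which we identify with $\F_2^n$. We view a distribution on a finite set as a
vector, so that $\tv(P,Q)=\frac12\|P-Q\|_1$, and we write $P\approx_\delta Q$ if
$\tv(P,Q)\le\delta$. The $\ell_1$ norm is multiplicative under tensor products,
and the distance between two product distributions is at most the sum of the
distances between their factors.

A sampler $\Samp:\zo^n\to(\zo^m)^t$ is \emph{explicit} if its whole output can
be computed in time $\poly(n,m,t)$. Where we use a known construction with very
many outputs, each single output is computable in time polynomial in the lengths
of the seed, the index and that output. Error parameters lie in $(0,1)$, and
$m,t,\ell$ are positive integers.

\subsection{Existing explicit constructions}

\begin{prop}\label{prop:tools}
The following objects have explicit constructions.
\begin{enumerate}
\item \emph{(Extractors \cite[Theorem 1.5]{GUV09}.)} For $2r\le n$, a
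  $(2r,\eps)$ extractor $\zo^n\times\zo^d\to\zo^r$ with $d=O(\log(n/\eps))$.
\item \emph{(Samplers \cite{Zuc97,RVW00,GUV09}.)} A $(\delta,\eps)$ averaging
  sampler for $[0,1]$-valued functions on $\zo^m$, with randomness complexity
  between $m$ and $m+O(\log(2/\delta\eps))$. Its sample complexity is a power of
  two and is at most $\poly(\log(2/\delta),1/\eps)$, regardless of $m$.
\item \emph{(Small bias \cite{NN93,AGHP92}.)} A map $B:\zo^h\to\F_2^m$ with
  $h=O(\log(2m/\lambda))$ that is \emph{$\lambda$-biased}, meaning that
  $|\E(-1)^{\langle\xi,B(U_h)\rangle}|\le\lambda$ for all $\xi\ne0$.
\item \emph{(Bounded independence \cite{Jof74}.)} A sequence of $N$ uniform and
  $p$-wise independent elements of $\zo^a$, generated from
  $p\cdot\max(a,\lceil\log N\rceil)$ random bits.
\end{enumerate}
\end{prop}

We use extractors in the presence of side information, in the following standard
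form.

\begin{lem}\label{lem:side}
For $2r\le n$ there is an explicit $\Ext:\zo^n\times\zo^d\to\zo^r$ with
$d=O(\log(n/\eps))$ such that for every function $W:\zo^n\to\zo^w$ with
$w+2r+\log(2/\eps)\le n$, and for $X\sim U_n$,
\[
  \bigl(W(X),\Ext(X,U_d)\bigr)\approx_\eps\bigl(W(X),U_r\bigr).
\]
\end{lem}
\begin{proof}
Take a $(2r,\eps/2)$ extractor. The values $a$ with
$\Pr[W(X)=a]<2^{-w}\eps/2$ have total probability at most $\eps/2$. Given any
other value of $W(X)$, each value of $X$ has probability at most
$2^{w-n}\cdot2/\eps\le2^{-2r}$, so the extractor applies.
\end{proof}

Small-bias shifts of a random point reproduce the distribution of a short
output.

\begin{lem}\label{lem:mixing}
Let $B:\zo^h\to\F_2^m$ be $\lambda$-biased. Let $F$ assign to each $z\in\F_2^m$
a distribution $F(z)$ on $\zo^\ell$, and put $\mu=\E_zF(z)$. Then
\[
  \E_{z\sim U_m}\Bigl\|\E_{u\sim U_h}F(z+B(u))-\mu\Bigr\|_1\le\lambda2^{\ell/2}.
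\]
\end{lem}
\begin{proof}
Fix $a\in\zo^\ell$. The coordinate $F_a$ takes values in $[0,1]$, so
$\E F_a^2\le\mu_a$. Averaging over the shifts $B(u)$ multiplies each nonconstant
Fourier coefficient of $F_a$ by a number of absolute value at most $\lambda$. By
Cauchy--Schwarz and Parseval,
$\E_z|\E_uF_a(z+B(u))-\mu_a|\le\lambda\sqrt{\mu_a}$. Now sum over $a$ and use
$\sum_a\sqrt{\mu_a}\le2^{\ell/2}$.
\end{proof}

\section{Extracting from the sampler's own seed}

In the next lemma, $g_i(x,\sigma)$ stands for the output of run $i$ when the
seed is $x$ and the label is $\sigma$. The functions $g_i$ are arbitrary, and
each of them may depend on all of $x$.

\begin{lem}[Selection]\label{lem:select}
Let $n,t,\ell,b,R\ge1$ and $w\ge0$ be integers such that
\begin{equation}\label{eq:room}
  w+t\ell2^b+2tb+\log(2R/\delta)\le n .
\end{equation}
Then there is an explicit map $\Sel:\zo^n\times\zo^d\to(\zo^{bR})^t$ with
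$d=O(R\log(nR/\delta))$ such that for all functions $W:\zo^n\to\zo^w$ and
$g_1,\dots,g_t:\zo^n\times\zo^{bR}\to\zo^\ell$,
\[
  \Bigl(W(X),\bigl(g_i(X,\Sel(X,S)_i)\bigr)_{i\le t}\Bigr)
  \approx_\delta
  \Bigl(W(X),\bigl(g_i(X,Y_i)\bigr)_{i\le t}\Bigr),
\]
where $X,S,Y_1,\dots,Y_t$ are independent and uniform.
\end{lem}
\begin{proof}
Let $\Ext$ be the map of Lemma~\ref{lem:side} with output length $tb$ and error
$\delta/R$, and read its output as $t$ digits in $\zo^b$. A label consists of
$R$ digits. For $s=(s_1,\dots,s_R)$, define
\[
  \Sel(x,s)_i=\bigl(\Ext(x,s_1)_i,\dots,\Ext(x,s_R)_i\bigr).
\]
Write $Y_i=(Y_{i,1},\dots,Y_{i,R})$. For $0\le r\le R$, let $H_r$ be the
distribution of $W(X)$ and the $t$ outputs when the first $r$ digits of each
label come from $\Sel(X,S)$ and the remaining digits come from the $Y_i$. The
distributions in the statement are $H_R$ and $H_0$, so it suffices to show that
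$H_r\approx_{\delta/R}H_{r-1}$.

Condition on the seeds $s_1,\dots,s_{r-1}$ and on the digits $y_{i,j}$ with
$j>r$. This leaves $X$, $S_r$ and the digits $Y_{i,r}$ independent and uniform.
For $i\le t$ and $c\in\zo^b$, put
\[
  T_{i,c}(x)=g_i\Bigl(x,\bigl(\Ext(x,s_1)_i,\dots,\Ext(x,s_{r-1})_i,\;c,\;
  y_{i,r+1},\dots,y_{i,R}\bigr)\Bigr),
\]
and let $T(x)$ consist of $W(x)$ and all the $T_{i,c}(x)$. This is a fixed
function of $x$ with $w+t\ell2^b$ output bits. By \eqref{eq:room} and
Lemma~\ref{lem:side},
\[
  \bigl(T(X),\Ext(X,S_r)\bigr)\approx_{\delta/R}
  \bigl(T(X),(Y_{i,r})_{i\le t}\bigr).
\]
Apply to both sides the map that takes a table and digits $c_1,\dots,c_t$, and
returns $W$ together with the entries $T_{i,c_i}$. The left side becomes $H_r$
and the right side becomes $H_{r-1}$, both under our conditioning. Averaging over
the conditioning finishes the proof.
\end{proof}

\begin{rmrk}\label{rmrk:aux}
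The map $\Sel$ does not depend on $W$ or on the $g_i$. These functions may
therefore involve further randomness that is independent of $X$, $S$ and the
$Y_i$, since we can condition on it.
\end{rmrk}

When the outputs are polynomially shorter than $x$, a constant number of rounds
is enough.

\begin{cor}\label{cor:select}
Fix constants $\beta\in(0,1)$ and $c\ge1$, and let $n$ be sufficiently large.
Suppose that $t\ell\le n^{1-\beta}$, $a\le c\log n$ and $\delta\ge2^{-n/2}$. Then
there is an explicit $\Sel:\zo^n\times\zo^d\to(\zo^a)^t$ with
$d=O_{\beta,c}(\log(n/\delta))$ such that for all
$g_1,\dots,g_t:\zo^n\times\zo^a\to\zo^\ell$,
\[
  \bigl(g_i(X,\Sel(X,S)_i)\bigr)_{i\le t}\approx_\delta
  \bigl(g_i(X,Y_i)\bigr)_{i\le t}.
\]
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:select} with $w=0$, $b=\lfloor(\beta/2)\log n\rfloor$ and
$R=\lceil c\log n/b\rceil=O(1)$, and keep the first $a$ bits of each label. The
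left side of \eqref{eq:room} is at most $3n^{1-\beta/2}+n/2+O(1)$, which is at
most $n$ for large $n$.
\end{proof}

\section{Faithful samplers}
\subsection{Any number of samples}

\begin{thm}\label{thm:max}
For all $m$, $t$, $\ell\le m$ and $\delta$, there is an explicit $(\ell,\delta)$
faithful sampler $\Samp:\zo^n\to(\zo^m)^t$ with
\[
  n=\max(m,t\ell)+O\bigl((\ell+\Lambda)\,\Lambda\log(2t)\bigr).
\]
\end{thm}
\begin{proof}
Let $B:\zo^h\to\F_2^m$ be $\lambda$-biased for $\lambda=\delta2^{-\ell/2}/t$, so
that $h=O(\ell+\Lambda)$. Put
\[
  n_0=\max(m,t\ell)+4\ell+\lceil\log(4th/\delta)\rceil .
\]
For $x\in\zo^{n_0}$, let $\bar x$ denote its first $m$ bits.

Split the indices $1,\dots,t$ into consecutive batches $I_1,\dots,I_J$. When
$u_j$ indices remain, the batch $I_j$ takes $t_j=\lceil u_j/4\rceil$ of them.
Thus $J\le t$ and $J=O(\log(2t))$. The batches before $I_j$ produce
$w_j=(t-u_j)\ell$ output bits, and
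\[
  w_j+2t_j\ell+2t_j\le w_j+4t_j\ell\le t\ell+4\ell .
\]
So \eqref{eq:room} holds for source length $n_0$, with $t_j$ labels, $w=w_j$,
$b=1$, $R=h$ and error $\delta/2t$. Let $\Sel_j$ be the map given by
Lemma~\ref{lem:select} for these parameters, with its labels indexed by $I_j$.
Its seed has length $O(h\Lambda)$. Define
\[
  \Samp(x,s_1,\dots,s_J)_i=\bar x+B\bigl(\Sel_j(x,s_j)_i\bigr)
  \qquad\text{for }i\in I_j .
\]
The randomness complexity is $n_0+O(Jh\Lambda)$, as claimed.

Fix $f_1,\dots,f_t$, and let $\mu_i$ be the distribution of $f_i(U_m)$. For
$0\le j\le J$, let $G_j$ be the distribution of the outputs when the batches
$I_1,\dots,I_j$ use the samples above and all later indices use fresh
independent samples. We must compare $G_J$ with $G_0$.

To compare $G_j$ with $G_{j-1}$, we may ignore the batches after $I_j$, which are
independent of everything else. Condition on $s_1,\dots,s_{j-1}$. The outputs of
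the batches before $I_j$ are then a function $W(x)$ with $w_j$ output bits. Apply
Lemma~\ref{lem:select} to this $W$ and to
$g_i(x,\sigma)=f_i(\bar x+B(\sigma))$. At a cost of $\delta/2t$, it lets us
replace the labels of $I_j$ by independent uniform labels.

After this replacement, the outputs of $I_j$ are independent given $x$. The one
with index $i$ has the distribution $P_{i,x}$ of $f_i(\bar x+B(U_h))$. Replacing
each $P_{i,x}$ by $\mu_i$ yields $G_{j-1}$, and by Lemma~\ref{lem:mixing} it
costs at most
\[
  \sum_{i\in I_j}\E_x\tv(P_{i,x},\mu_i)
  \le t_j\cdot\frac{\lambda2^{\ell/2}}2=\frac{t_j\delta}{2t}.
\]
Summing over $j$ gives $\tv(G_J,G_0)\le J\delta/2t+\delta/2\le\delta$.
\end{proof}

\subsection{Logarithmic overhead}

The labels in Theorem~\ref{thm:max} are longer than $\log(1/\delta)$, and every
round of selection spends another $\log(1/\delta)$ bits. To save on this when
$\delta$ is small, we use selection only for labels of length $O(\log m)$. The
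remaining error is removed by further shifts with bounded independence, following
\cite{GMRTV12,GKM18}. We first need lists of shifts that are accurate with very
high probability.

\begin{lem}\label{lem:list}
For all $m,\ell$ and $0<\eta,\gamma\le1/2$, there is an explicit
$A:\zo^r\times\zo^a\to\F_2^m$ with
\[
  r=O\bigl(\ell+\log(m/\eta\gamma)\bigr),\qquad
  a=O\bigl(\ell+\log(1/\eta)+\log\log(2/\gamma)\bigr),
\]
such that for every $F$ and $\mu$ as in Lemma~\ref{lem:mixing},
\[
  \Pr_{z\sim U_m,\;y\sim U_r}
  \Bigl[\bigl\|\E_{\sigma\sim U_a}F(z+A(y,\sigma))-\mu\bigr\|_1>\eta\Bigr]
  \le\gamma .
\]
\end{lem}
\begin{proof}
Let $B:\zo^h\to\F_2^m$ have bias $\eta\gamma2^{-\ell/2}/4$. Let $\Samp$ be the
$(\gamma2^{-\ell-1},\eta2^{-\ell-1})$ averaging sampler on $\zo^h$ from
Proposition~\ref{prop:tools}, and put $A(y,\sigma)=B(\Samp(y)_\sigma)$. By
Lemma~\ref{lem:mixing} and Markov's inequality, $\E_uF(z+B(u))$ is within
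$\eta/2$ of $\mu$ in $\ell_1$ except with probability $\gamma/2$ over $z$. For
each $z$, apply the sampler to the $2^\ell$ coordinates of
$u\mapsto F(z+B(u))$. Except with probability $\gamma/2$ over $y$, the total
error over these coordinates is at most $\eta/2$.
\end{proof}

\begin{thm}\label{thm:short}
Fix constants $\beta\in(0,1)$ and $C\ge1$. For all $m\ge2$, $t\le m^{1-\beta}$,
$\ell\le C\log m$ and $\delta\ge2^{-m/4}$, there is an explicit $(\ell,\delta)$
faithful sampler $\Samp:\zo^n\to(\zo^m)^t$ with
\[
  n=m+O_{\beta,C}\bigl(\Lambda\log(2+\Lambda/\log m)\bigr).
\]
\end{thm}
\begin{proof}
If $m$ is bounded in terms of $\beta$ and $C$, independent samples suffice, so
assume that $m$ is large.

\emph{Parameters.} Put $\eta_j=m^{-2^{j+1}}$, and let $J\ge0$ be least such that
$\eta_J\le\delta/4t$. Then $J+1=O(\log(2+\Lambda/\log m))$, and
$2^j\log m=O(\Lambda)$ for all $j\le J$. Let $\gamma=2^{-K\Lambda}$ for a
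constant $K\ge2$. Let $A_j:\zo^{r_j}\times\zo^{a_j}\to\F_2^m$ be the map of
Lemma~\ref{lem:list} with parameters $\eta_j$ and $\gamma$.

Since $\log\Lambda=O(\log m)$, we have $a_j=O(2^j\log m+\log K)$ with a hidden
constant that does not depend on $K$. Hence
$t2^{a_j}(J+1)/\delta\le(K2^\Lambda)^{O(1)}$, and we can fix $K$ so that
\begin{equation}\label{eq:gamma}
  t2^{a_j}\gamma\le\frac{\delta}{8(J+1)}\qquad\text{for all }j\le J .
\end{equation}
With $K$ fixed, $r_j=O(\Lambda)$ and $a_j=O(2^j\log m)$. For $1\le j\le J$, put
\[
  p_j=\left\lceil\frac{\log(16(J+1)/\delta)}{2^{j-1}\log m}\right\rceil .
\]

\emph{Construction.} Choose $x\in\F_2^m$ and $y_0,\dots,y_J$ uniformly, and
output the samples
\[
  z_i=x+\sum_{j=0}^JA_j(y_j,\sigma_{i,j}).
\]
The labels of level $0$ are $\sigma_{i,0}=\Sel(x,s)_i$, where $\Sel$ is the map
of Corollary~\ref{cor:select} with error $\delta/4$ and $s$ is uniform. The
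corollary applies because $t\ell\le m^{1-\beta/2}$ and $a_0=O(\log m)$. For each
$j\ge1$, the labels $\sigma_{1,j},\dots,\sigma_{t,j}$ are $p_j$-wise independent
and come from a separate seed of length $O(p_j2^j\log m)=O(\Lambda)$. The
randomness complexity is $m+O((J+1)\Lambda)$.

\emph{Analysis.} Fix $f_1,\dots,f_t$, and let $\mu_i$ be the distribution of
$f_i(U_m)$. We make the labels fully independent one level at a time. By
Corollary~\ref{cor:select} and Remark~\ref{rmrk:aux}, doing so for level $0$
changes the distribution of the outputs by at most $\delta/4$.

For $0\le j\le J+1$ and fixed $y_0,\dots,y_{j-1}$, let $F_{i,j}(z)$ be the
distribution of $f_i(z+\sum_{q<j}A_q(y_q,Y_q))$, where the $Y_q$ are independent
and uniform. Each $F_{i,j}$ has mean $\mu_i$ over a uniform $z$, and for $j\ge1$,
\[
  F_{i,j}(z)=\E_\sigma F_{i,j-1}\bigl(z+A_{j-1}(y_{j-1},\sigma)\bigr).
\]
The function $F_{i,j-1}$ does not depend on $y_{j-1}$. So if $v$ is uniform and
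independent of $y_0,\dots,y_{j-1}$, Lemma~\ref{lem:list} gives
\begin{equation}\label{eq:close}
  \Pr\bigl[\|F_{i,j}(v)-\mu_i\|_1>\eta_{j-1}\bigr]\le\gamma .
\end{equation}

Now let $1\le j\le J$, and suppose that the levels below $j$ already have
independent labels. For $i\le t$ and $c\in\zo^{a_j}$, put
\[
  v_{i,c}=x+A_j(y_j,c)+\sum_{q>j}A_q(y_q,\sigma_{i,q}),\qquad
  \xi_i(c)=F_{i,j}(v_{i,c})-\mu_i .
\]
Each $v_{i,c}$ is uniform and independent of $y_0,\dots,y_{j-1}$. By
\eqref{eq:gamma} and \eqref{eq:close}, except with probability $\delta/(8(J+1))$
we have $\|\xi_i(c)\|_1\le\eta_{j-1}$ for all $i$ and $c$. Condition on values of
$x$, of all the $y_q$, and of the labels above level $j$ for which this holds.
The outputs then have distribution
\[
  \E\bigotimes_{i=1}^t\bigl(\mu_i+\xi_i(\sigma_{i,j})\bigr)
  =\sum_{I\subseteq\{1,\dots,t\}}
  \E\Bigl[\bigotimes_{i\in I}\xi_i(\sigma_{i,j})\otimes
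  \bigotimes_{i\notin I}\mu_i\Bigr],
\]
where the expectation is over the labels of level $j$, and tensor factors are
placed in the order of their indices. The terms with $|I|\le p_j$ are the same
for $p_j$-wise independent labels as for fully independent ones. Since
$t\eta_{j-1}\le m^{-2^{j-1}}\le1/2$, in either case the other terms have total
$\ell_1$ norm at most
\[
  \sum_{e>p_j}(t\eta_{j-1})^e\le(t\eta_{j-1})^{p_j}\le\frac{\delta}{16(J+1)} .
\]
Making level $j$ independent therefore costs at most $3\delta/(16(J+1))$ in total
variation distance.

Once all the labels are independent, the outputs given $x,y_0,\dots,y_J$ have
distribution $\bigotimes_iF_{i,J+1}(x)$. By \eqref{eq:close}, except with
probability $t\gamma\le\delta/8$ this is within distance $t\eta_J/2\le\delta/8$
of $\bigotimes_i\mu_i$. The total error is at most
$\delta/4+3\delta/16+\delta/4<\delta$.
\end{proof}

\subsection{Lower bounds}

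\begin{prop}\label{prop:lb}
Let $\Samp:\zo^n\to(\zo^m)^t$ be an $(\ell,\delta)$ faithful sampler with
$\ell\le m$ and $\delta\le1/2$. Then $n\ge\max(m,t\ell)-1$. If also $t\ge2$ and
$\delta\ge2^{-m}$, then $n\ge m+\log(1/\delta)-3$.
\end{prop}
\begin{proof}
Write $z_i=\Samp(U_n)_i$. Let each $f_i$ output the first $\ell$ bits of its
input. The outputs take at most $2^n$ values and are $\delta$-close to
$U_{t\ell}$, so $2^n\ge2^{t\ell-1}$. Next let $Z$ be the support of $z_t$. Taking
$f_t$ to be the indicator of $Z$ gives $2^n\ge|Z|\ge2^{m-1}$.

For the last claim, define $\pi:\zo^m\to\zo^m$ as follows. For $z\in Z$, choose
one seed for which $z_t=z$, and let $\pi(z)$ be the value of $z_1$ on that seed.
Define $\pi$ arbitrarily elsewhere. Let $g:\zo^m\to\{\pm1\}$ be a uniformly
random function, and put $f_1=g$ and $f_t=g\circ\pi$. Averaged over $g$, the
expectation of $f_1(z_1)f_t(z_t)$ is $\Pr[z_1=\pi(z_t)]\ge|Z|2^{-n}$. For
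independent samples the same average is $2^{-m}$. For each $g$ the two
expectations differ by at most $2\delta$, so
$2^{m-1-n}\le2\delta+2^{-m}\le3\delta$.
\end{proof}

Theorem~\ref{thm:max} needs the functions to be fixed in advance. The following
is a simple variant of a lower bound of Hoza and Klivans \cite{HK18}.

\begin{prop}\label{prop:adaptive}
Let $\ell\le m$ and $\delta\le1/2$. Suppose that the outputs under
$\Samp:\zo^n\to(\zo^m)^t$ are $\delta$-close to the outputs under independent
samples even when $f_t$ may depend on the first $t-1$ outputs. Then
$n\ge m+(t-1)\ell-1$.
\end{prop}
\begin{proof}
Let $f_1,\dots,f_{t-1}$ output the first $\ell$ bits of their inputs. Given their
outputs $a$, let $f_t$ be the indicator of the set $Z_a$ of last samples produced
by seeds that are consistent with $a$. Under $\Samp$, the last output is always
$1$. Since $\sum_a|Z_a|\le2^n$, under independent samples it is $1$ with
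probability at most $2^{n-(t-1)\ell-m}$. This probability must be at least $1/2$.
\end{proof}

\section{Constructions of averaging samplers}
\subsection{Unbounded functions}

After rounding, Theorem~\ref{thm:short} applies to any real-valued function of
polynomial magnitude.

\begin{cor}\label{cor:coupling}
Fix constants $\beta\in(0,1)$ and $C\ge1$, and let $m\ge2$, $t\le m^{1-\beta}$
and $\delta\ge2^{-m/4}$. There is an explicit sampler with $t$ samples
$z_1,\dots,z_t$ and overhead $O_{\beta,C}(\Lambda\log(2+\Lambda/\log m))$ that
has the following property. For all $f_1,\dots,f_t:\zo^m\to[-m^C,m^C]$, its
samples can be coupled with independent uniform $z_1',\dots,z_t'$ so that with
probability at least $1-\delta$,
\[
  |f_i(z_i)-f_i(z_i')|\le m^{-C}\qquad\text{for all }i .
\]
\end{cor}
\begin{proof}
The function $\lfloor m^Cf_i\rfloor$ takes $\poly(m)$ values. By
Theorem~\ref{thm:short}, there is a coupling under which these rounded values
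agree for all $i$ with probability at least $1-\delta$.
\end{proof}

Following \cite{Agr19}, call $f:\zo^m\to\R$ \emph{subexponential} if it has mean
zero and $\ln\E e^{\theta f(U_m)}\le\theta^2/8$ for all $|\theta|\le2$. It is
\emph{subgaussian} if this holds for all real $\theta$, so subgaussian functions
are a special case.

\begin{cor}\label{cor:subexp}
Fix $\beta\in(0,1)$, and suppose that
$t=\lceil2\ln(4/\delta)/\eps^2\rceil\le m^{1-\beta}$. Then there is an explicit
$(\delta,\eps)$ averaging sampler for subexponential functions with $t$ samples
and overhead $O_\beta(\Lambda\log(2+\Lambda/\log m))$.
\end{cor}
\begin{proof}
Chernoff's bound with $\theta=\pm2\eps$ shows that the mean of $t$ independent
samples exceeds $\eps/2$ in absolute value with probability at most
$2e^{-t\eps^2/2}\le\delta/2$. This settles the case of bounded $m$. For large
$m$, the hypothesis gives $\delta/2\ge2^{-m/4}$ and $1/m\le\eps/2$. Taking
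$\theta=\pm2$ in the definition gives $2^{-m}e^{2|f(z)|}\le e^{1/2}$ for every
$z$, so $|f|\le m$. Now apply Corollary~\ref{cor:coupling} with $C=1$ and error
$\delta/2$.
\end{proof}

\subsection{Normed spaces}

For bounded functions, it is enough to draw independent samples from a list whose
mean is approximately right. This saves the factor $\log(2+\Lambda/\log m)$.

Say that $t$ samples \emph{suffice} for $(V,\eps,\delta)$, where $V$ is a real
normed space, if the following holds for every finitely supported distribution on
the unit ball of $V$: with probability at least $1-\delta$, the mean of $t$
independent samples is within $\eps$ of the expectation. Samplers for normed
spaces were introduced in \cite{XZ25}.

\begin{thm}\label{thm:normed}
Fix constants $\beta\in(0,1)$ and $C\ge1$. Let $td\le m^{1-\beta}$,
$\eps\ge m^{-C}$ and $\delta\ge2^{-m/4}$. There is an explicit
$\Samp:\zo^n\to(\zo^m)^t$ with $n=m+O_{\beta,C}(\log(2m/\delta))$ that has the
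following property. If $V$ is any $d$-dimensional normed space such that $t$
samples suffice for $(V,\eps,\delta)$, and $f$ maps $\zo^m$ into its unit ball,
then
\[
  \Pr_{x\sim U_n}\left[\Bigl\|\frac1t\sum_{i=1}^tf(\Samp(x)_i)-\E f(U_m)\Bigr\|
  >2\eps\right]\le3\delta .
\]
\end{thm}
\begin{proof}
We may assume that $m$ is large. Let $S$ be the $(\delta/d,\eps/4d)$ averaging
sampler on $\zo^m$ from Proposition~\ref{prop:tools}. It has $2^a=\poly(m)$
samples, and its seed $x$ has $m+O(\log(m/\delta))$ bits. Let $\bar x$ be the
first $m$ bits of $x$. Our sampler outputs $S(x)_{\sigma_i}$ for $i\le t$, where
$\sigma=\Sel(\bar x,s)$. Here $\Sel$ comes from Corollary~\ref{cor:select}, with
error $\delta$ and $\ell=O(d\log m)$, so that $t\ell\le m^{1-\beta/2}$.

By Auerbach's lemma, $V$ has a basis in which
$\max_j|v_j|\le\|v\|\le\sum_j|v_j|$ for every $v$. The coordinates of $f$ then
lie in $[-1,1]$. With probability at least $1-\delta$, the list $S(x)$ estimates
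each of them to within $\eps/2d$, and hence estimates $\E f(U_m)$ to within
$\eps/2$ in norm. Let $\tilde f$ be obtained by rounding each coordinate of $f$
with error at most $\eps/4d$. Then $\|\tilde f-f\|\le\eps/4$ everywhere, and the
values of $\tilde f$ can be written with $\ell$ bits.

If the labels $\sigma_i$ were independent and uniform, then given $x$ we would be
sampling independently from the list. With probability at least $1-2\delta$, the
sample mean of $\tilde f$ would be within $\eps+\eps/2+\eps/4$ of $\E f(U_m)$. By
Corollary~\ref{cor:select} and Remark~\ref{rmrk:aux}, the same holds for the
actual labels with probability at least $1-3\delta$. Undoing the rounding costs
another $\eps/4$.
\end{proof}

\subsection{Bounded functions}\label{sec:bounded}

For $[0,1]$-valued functions, the number of samples can be any polynomial in $m$.
We group the samples into cells, use bounded independence within each cell, and
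use selection to make the cells behave independently.

\begin{thm}\label{thm:bounded}
Fix a constant $C\ge1$. If $\eps\ge m^{-C}$ and $\log(2/\delta)\le m^{1/4}$, then
there is an explicit $(\delta,\eps)$ averaging sampler for $[0,1]$-valued
functions on $\zo^m$ with sample complexity at most $82\log(2/\delta)/\eps^2$ and
randomness complexity $m+O_C(\log(2/\delta\eps))$.
\end{thm}
\begin{proof}
Put $k=\log(2/\delta)$ and $t_0=\lceil40k/\eps^2\rceil$. Let $P_0$ be a large
integer depending on $C$. If $m<P_0$, we take $t_0$ independent samples, which
costs $O_C(1)$ bits. Otherwise put
\[
  P=\bigl\lceil\max(k^4,\eps^{-1/C},P_0)\bigr\rceil\le m,\qquad
  N=\lceil t_0/P^{3/4}\rceil,\qquad T=\lceil t_0/N\rceil .
\]
We will use $T$ cells of $N$ samples each. Note that $t_0\le TN\le2t_0$, that
$T\le P^{3/4}+1$, and that $\log P=O_C(\log(2k/\eps))$.

\emph{Construction.} Let $\eta=\min(\eps/8,1/2N)$. The $(\delta/16,\eta)$
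averaging sampler of Proposition~\ref{prop:tools} has $L_2\le P^c$ samples on any
domain, where $c$ depends only on $C$. Put $K=8c+24$ and
$p=2\lceil K(1+k/\log P)\rceil\le6Kk$. We combine four objects.
\begin{enumerate}
\item A $(\delta/8,\eps/8)$ averaging sampler $S_1$ on $\zo^m$, with seed $x$ and
  $L_1=\poly(k/\eps)$ samples. Let $\bar x$ be the first $P$ bits of $x$.
\item A generator $H$ of $N$ uniform and $p$-wise independent indices in
  $\{1,\dots,L_1\}$. Its seed length is $h=O_C(p\log P)=O_C(k+\log P)$.
\item The $(\delta/16,\eta)$ averaging sampler $S_2$ on $\F_2^h$, with seed $y$.
  For a uniform $u\in\F_2^h$, put $v_\sigma=u+S_2(y)_\sigma$ for each of the
  $L_2$ labels $\sigma$.
\item The map $\Sel$ of Corollary~\ref{cor:select} with source length $P$, $T$
  labels of length $\log L_2$, $\ell=O(\log(2/\eps))$ and error $\delta/8$. Its
  hypotheses hold for large $P_0$, since $T\ell\le P^{4/5}$ and $k\le P^{1/4}$.
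\end{enumerate}
Let $\sigma_i=\Sel(\bar x,s)_i$. Cell $i$ consists of the $N$ entries of the list
$S_1(x)$ whose indices are given by $H(v_{\sigma_i})$. The seed $(x,u,y,s)$ has
length $m+O_C(k+\log(1/\eps))$, and there are $TN\le82k/\eps^2$ samples.

\emph{Analysis.} Fix $f:\zo^m\to[0,1]$. Let $\mu_x$ be its mean on the list
$S_1(x)$, and let $g_x(v)$ be its mean on the entries indexed by $H(v)$. For a
uniform $v$, the variable $g_x(v)$ has mean $\mu_x$ and variance at most $1/4N$.
Its $p$th central moment equals that of a mean of $N$ independent $[0,1]$-valued
variables. That mean is subgaussian by Hoeffding's lemma, so this moment is at
most $(p/N)^{p/2}$.

Put $\tau=1/(N\eps)$. We claim that
\begin{equation}\label{eq:outlier}
  \Pr_v\bigl[|g_x(v)-\mu_x|>\tau\bigr]\le P^{-p/16}\le\frac{\delta}{8L_2}.
\end{equation}
If $N=1$, then $\tau>1$ and the probability is zero. If $N\ge2$, then
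$N\le2t_0/P^{3/4}$, so $pN\eps^2\le492Kk^2P^{-3/4}\le P^{-1/8}$ for large $P_0$.
Markov's inequality bounds the probability by $(pN\eps^2)^{p/2}$, which proves
the first inequality. The second holds because
$P^{-p/16}\le P^{-K/8}2^{-Kk/8}\le P^{-c}2^{-3k}$.

Let $\mu'$ be the mean of $g_x(v_\sigma)$ over a uniform label $\sigma$. Each of
the following three statements fails with probability at most $\delta/8$ over
$(x,u,y)$.
\begin{itemize}
\item $|\mu_x-\E f(U_m)|\le\eps/8$. This is the guarantee of $S_1$.
\item $|\mu'-\mu_x|\le\eps/8$ and $\E_\sigma(g_x(v_\sigma)-\mu_x)^2\le1/N$. For
  fixed $x$ and $u$, this is the guarantee of $S_2$ for two $[0,1]$-valued
  functions.
\item $|g_x(v_\sigma)-\mu_x|\le\tau$ for every $\sigma$. This follows from
  \eqref{eq:outlier} and a union bound, since each $v_\sigma$ is uniform and
  independent of $x$.
\end{itemize}

Suppose that all three hold and that the labels $\sigma_i$ are independent and
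uniform. Then the cell means $g_x(v_{\sigma_i})$ are independent, have mean
$\mu'$ and variance at most $1/N$, and lie within $2\tau$ of $\mu'$. By
Bernstein's inequality, their average differs from $\mu'$ by more than $\eps/2$
with probability at most
\[
  2\exp\left(-\frac{T\eps^2/4}{2/N+2\tau\eps/3}\right)
  =2\exp\left(-\frac{3TN\eps^2}{32}\right)\le\frac\delta8 .
\]
So with independent labels, the average of the cell means is within $3\eps/4$ of
$\E f(U_m)$ with probability at least $1-\delta/2$.

Finally, round each cell mean to $\ell$ bits, with error at most $\eps/16$. By
Corollary~\ref{cor:select} and Remark~\ref{rmrk:aux}, the joint distribution of
the rounded cell means changes by at most $\delta/8$ when we return to the actual
labels. Hence with probability at least $1-5\delta/8$, the average of all $TN$
samples is within $3\eps/4+2\eps/16<\eps$ of $\E f(U_m)$.
\end{proof}

\end{document}
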